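# Boundary renormalisation of the random matching problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the optimal matching, for the quadratic cost, of two independent samples of $n$ uniform points in the unit cube of dimension $d\ge3$. The leading order of the expected cost is known. We show that the next term is created by the boundary and determine its size. In dimension three it is an explicit logarithm: the expected cost is $\beta_3n^{1/3}+\frac1{2\pi}\log n+O(1)$. For $d\geq4$ the correction is positive and of exact order $n^{1-3/d}$. The logarithm has the same origin as the boundary renormalisation of the three-dimensional parabolic Anderson model.

## 1 Introduction

Fine predictions for random matchings are usually made on the torus, where there is no boundary to deal with. The classical problem, however, is posed in a cube. Let $\Omega\subset\mathbb R^d$ be a rectangular box of unit volume, let $X_1,\dots,X_n,Y_1,\dots,Y_n$ be independent uniform points of $\Omega$, and set
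$$C_n(\Omega)=\min_{\sigma\in S_n}\sum_{i=1}^n|Y_i-X_{\sigma(i)}|^2 .$$
In the square one has $\mathbf EC_n\sim\frac1{2\pi}\log n$ [AKT84, AST19]. For $d\ge3$, Goldman and Trevisan [GT21], extending the case $d\geq 5$ of [BB13], proved that
$$\lim_{n\to\infty}n^{2/d-1}\,\mathbf EC_n([0,1]^d)=\beta_d\in(0,\infty).\tag{1.1}$$
The proof uses subadditivity, which controls the error from one side only. The influence of boundary conditions on the leading constant is studied in [HGT24, Xu26, HW26], and the fluctuations of the cost in [FM26]. On the torus, Caracciolo, Lucibello, Parisi and Sicuro [CLPS14] predicted that the term following $n^{1-2/d}$ is a constant. For the cube, to our knowledge, neither the next term nor its order was known.

This article determines the rate of convergence in (1.1) in every dimension $d\ge3$. The guiding idea comes from the work of Gerencsér and Hairer [GH21] on singular SPDEs with Neumann boundary conditions.

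### 1.1 Dimension three

**Theorem 1.1.** *Let $d=3$, and let $|\partial\Omega|$ be the surface area of $\Omega$. Then*
$$\mathbf EC_n(\Omega)=\beta_3\,n^{1/3}+\frac{|\partial\Omega|}{12\pi}\log n+O(1).$$
*In particular, the coefficient of $\log n$ for the unit cube is $\frac1{2\pi}$.*

### 1.2 Higher dimensions

**Theorem 1.2.** *Let $d\ge4$. There are $c,C>0$, depending on $\Omega$, such that for all large $n$*
$$c\,n^{1-3/d}\le \mathbf EC_n(\Omega)-\beta_d\,n^{1-2/d}\le C\,n^{1-3/d}.$$

Both proofs need bounds on the matched distances that hold up to the boundary and lose no logarithm. These give the following statement.

**Theorem 1.3.** *Let $d\ge3$ and $1\le q<\infty$. The optimal permutation $\sigma$ satisfies*
$$\mathbf E\sum_{i}|Y_i-X_{\sigma(i)}|^q\le C_{q,\Omega}\,n^{1-q/d}.$$

*Remark 1.4.* Bounds of this type were conjectured in [DMT26]. They were proved in [GKT26] for general power costs, on the torus and up to logarithmic factors.

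*Remark 1.5.* We use reflections in the faces of $\Omega$, and so do not treat curved domains. Nor do we prove that the $O(1)$ term in Theorem 1.1, or the normalised correction in Theorem 1.2, converges.

### 1.3 The linearisation step

The ansatz of [CLPS14] replaces the cost by the electrostatic energy of the two samples, seen as opposite charges. This suggests $C_n\approx2\int_\Omega|\nabla\mathsf Y_\varepsilon|^2$. Here $\mathsf Y_\varepsilon$ solves the Neumann problem with a white noise source, mollified at scale $\varepsilon=n^{-1/d}$.

The same object governs the parabolic Anderson model. For $d=3$, [GH21, Lem. 3.1] shows that $\mathbf E|\nabla\mathsf Y_\varepsilon|^2$ exceeds its bulk value by about $1/(8\pi s)$ at distance $s$ from a face. This excess is not integrable, and it produces a mass $|\log\varepsilon|/(8\pi)$ per unit of boundary area. Multiplying by $2|\partial\Omega|$ gives the logarithm in Theorem 1.1.

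This is only a heuristic. The ansatz fails at the scale $\varepsilon$, which carries the much larger leading term. What we prove is that it correctly gives the *price of a wall* that divides a box into two halves. Summing these prices over scales yields the theorems.

To compare the problems with and without a wall, we move the points along the difference of the two electric fields, in a way that preserves their law exactly. Removing the wall is then straightforward. Inserting it is harder, because the deformed matching still crosses it. By duality, the price of these crossings is the integral of the remaining flux against the jump of the Kantorovich potential. At $r$ times the interparticle distance, we bound the averages of this flux by $r^{-2/3}$ and the increments of the potential by $r^{1/2}$. The product is summable over dyadic $r$.

Several ingredients have precedents. We rely on the harmonic approximation theorem of [GHO21]. Comparing primal and dual optimisers is standard in quantitative homogenisation [AS16]. Balancing a law-preserving deformation against a concentration bound is a method used for random minimal surfaces in [DEHP24]. Lemma 2.4 is a relative of the Efron–Stein inequality, and the dyadic sum in Lemma 5.3 is the one behind Young's integral.

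Section 2 collects notation and tools. Section 3 constructs the deformation and computes its energy. Section 4 estimates fluxes and potentials, and Section 5 contains the proofs of the theorems.

## 2 Preliminaries

### 2.1 Samples and test functions

From now on $d\ge3$ and we work at unit density. Thus $\Lambda$ is a box of integer volume whose longest side $L$ is large. Implicit constants may depend on $d$ and on a bound for the ratios of the sides, but not on $L$. We write $\|\cdot\|_p$ for the $L^p$ norm on the probability space. The notation $Z=O_p(a)$ means $\|Z\|_p\lesssim a$, and $Z=O_*(a)$ means that this holds for every finite $p$. We fix a radial mollifier $\rho\geq0$ supported in the unit ball, and put $\rho_r=r^{-d}\rho(\cdot/r)$.

A *sample* on $\Lambda$ is a pair $\mu=\sum\delta_{X_i}$, $\nu=\sum\delta_{Y_i}$, with $|\Lambda|$ points each, all independent and uniform. Put $\xi=\nu-\mu$. Let $\pi$ be the almost surely unique optimal matching, seen as a set of pairs $(x,y)$. Let $W$ be its cost and $w(\Lambda)=\mathbf EW$. We use two versions of its flux:
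$$j(f)=\sum_{(x,y)\in\pi}\int_0^1f\big(x+s(y-x)\big)\cdot(y-x)\,ds,\qquad \hat\jmath(f)=\sum_{(x,y)\in\pi}f(y)\cdot(y-x).$$
Note that $j(\nabla\zeta)=\xi(\zeta)$.

By Kantorovich duality there are potentials $u,v$ on $\Lambda$ with
$$u(x)+v(y)\le|x-y|^2,\qquad\text{with equality on }\pi.\tag{2.1}$$
We choose them as measurable functions of $(\mu,\nu)$. We also choose them conjugate to each other, so that every $x$ and every $y$ belongs to a pair for which equality holds.

Functions, vector fields, measures and $\pi$ are extended to $\mathbb R^d$ by repeated reflection in the faces of $\Lambda$. Folding $\mathbb R^d$ onto $\Lambda$ does not increase distances, so (2.1) persists. In particular, every finite part of the extended $\pi$ is an optimal matching of its endpoints. The word *smooth* always refers to the extension, so smooth vector fields are tangent to the faces. Unless we say otherwise, sums and integrals are still taken over $\Lambda$.

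A *test function* or *test field* at scale $r$, with $1\le r\lesssim L$, is a deterministic smooth $f$ with $|\nabla^kf|\lesssim_kr^{-k}$ whose support in $\Lambda$ has diameter $\lesssim r$. Each estimate below uses only finitely many of these bounds. Summing the reflections of a bump of radius $r$ produces such an $f$.

A random field $Z$ is *tame* if $\sup_{B_1(z)}|Z|=O_*(1)$ uniformly in $z$. For example, $z\mapsto(\mu+\nu)(B_1(z))$ is tame. If $Z$ is tame, then $\mathbf P(|Z(z)|+|Z(z')|\ge|z-z'|)$ decays faster than any power of $|z-z'|$. By Hölder's inequality, the supremum of a tame field over all points within a tame distance of $z$ is therefore tame. So is the number of sample points within such a distance. For a quantity attached to a point $y$, the notation $O_*(a(y))$ means that it is bounded by $a(y)$ times a tame field at $y$.

Finally, suppose that $\Lambda=\Sigma\times[-h,h]$. We call $\Sigma\times\{0\}$ the *wall* and denote it again by $\Sigma$. The two halves are $\Lambda^\pm$, and we put $[x]=1+|x_d|$.

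**Lemma 2.1.** *Let $\Theta$ be a random signed or vector measure on $\Lambda$ with $|\Theta|(B_1(z))=O_2(1)$. Assume that $\Theta(f)=O_2(r^{d-\alpha})$ for test functions or fields at scale $r$ whose support avoids $\Sigma$.*

*(i) If $f$ is random and smooth, with $\|\nabla^kf(x)\|_2\lesssim_k[x]^{-\gamma-k}$ for all $k$, then $\mathbf E|\Theta(f)|\lesssim\int_\Lambda[x]^{-\alpha-\gamma}dx$.*

*(ii) If $\Theta$ is vector valued, $\alpha<1$, and $\chi$ is a test function at scale $r$ whose support meets $\Sigma$, then $\Theta(\mathbf 1_{\Lambda^+}\nabla\chi)=O_2(r^{d-1-\alpha})$.*

*Proof.* Take a partition of unity by test functions at dyadic scales $s$, supported where $[x]\asymp s$. Only pieces with $s\asymp1$ meet $\Sigma$. For these we use the bound on $|\Theta|$, together with Sobolev embedding in case (i).

On any other piece in case (i), expand $f$ in a local Fourier series at scale $s$. The coefficients are $O_2(s^{-\gamma})$ and decay faster than any power of the frequency. By Cauchy–Schwarz the piece contributes $O_1(s^{d-\alpha-\gamma})$, and summation gives (i).

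In case (ii) there are $O((r/s)^{d-1})$ pieces at each scale $s\lesssim r$. Each contributes $O_2(r^{-1}s^{d-\alpha})$. ∎

### 2.2 Kernel bounds

Let $\Gamma$ be the fundamental solution of $-\Delta$. Let $G$ be the mean-zero Neumann Green's function of $\Lambda$, so that $-\Delta_xG(x,z)=\delta_z-|\Lambda|^{-1}$. It is a sum of $2^d$ reflected copies of the periodic Green's function. Hence, for $x,z\in\Lambda$,
$$|\nabla_{x,z}^kG(x,z)|\lesssim_k|x-z|^{2-d-k},\qquad|\nabla_xG(x,z)-\nabla\Gamma(x-z)|\lesssim\big(|x-z|+\operatorname{dist}(x,\partial\Lambda)\big)^{1-d}.\tag{2.2}$$

Kernels act on measures through their second variable. Put $\varphi=G\xi$. Since $\|\xi(\theta)\|_2\lesssim\|\theta\|_{L^2}$ for deterministic $\theta$, (2.2) gives, for test fields $f$ at scale $r$,
$$\int f\cdot\nabla\varphi=O_2(r^{d/2+1}),\qquad\int_{B_1(z)}|\nabla\varphi|=O_2(1).\tag{2.3}$$
For the second bound, the charges in $B_2(z)$ are estimated one by one.

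**Lemma 2.2.** *A test field $f$ at scale $r$ can be written as $f=\nabla\zeta+\sum_s(r/s)^dg_s$. Here $\zeta$ is smooth, $s$ runs through $r,2r,4r,\dots,S$ with $S\asymp L$, and $g_s$ is a divergence-free test field at scale $s$.*

*Proof.* Let $\Gamma_s$ be $\Gamma$ multiplied by a smooth radial cutoff at radius $s$. Set $A_r=\Gamma_r*f$, and $A_s=(\Gamma_s-\Gamma_{s/2})*f$ for $s>r$. Then $f+\Delta\sum A_s$ is $(r/L)^d$ times a test field at scale $L$. By reflection symmetry it has mean zero on a period cell. Add its periodic $(-\Delta)^{-1}$ to $A_S$.

Now $f=-\Delta\sum A_s$, and $A_s$ is $s^2(r/s)^d$ times a test field at scale $s$. Take $g_s=(s/r)^d(\nabla\operatorname{div}A_s-\Delta A_s)$. ∎

The next bound is standard; we include it because the sample is reflected. We write $\mathcal W_p$ for the Wasserstein distance between measures of equal mass.

**Lemma 2.3.** *Let $U\subset\mathbb R^d$ be a ball of radius $r$ or a box with sides $\asymp r$, where $1\le r\lesssim L$. With $\kappa=\mu(U)/|U|$, one has*
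$$\kappa-1=O_*(r^{-d/2}),\qquad\kappa\,\mathcal W_2^2(\mu|_U,\kappa\mathbf 1_U)=O_*(r^d).$$

*Proof.* Each sample point has a bounded number of images in $U$, so the first claim is Rosenthal's inequality.

Divide $U$ into cells of diameter $\lesssim1$ and volume $\gtrsim1$. Let $\bar\mu$ be the average of $\mu$ over each cell. Then $\mathcal W_2^2(\mu|_U,\bar\mu)\lesssim\mu(U)$. Moreover $\kappa\mathcal W_2^2(\bar\mu,\kappa\mathbf 1_U)\le4\|\bar\mu-\kappa\|^2_{H^{-1}}$, where the norm is dual to $\|\nabla\cdot\|_{L^2(U)}$; see [Pey18].

The function $\bar\mu-\kappa$ is a sum of $|\Lambda|$ independent centred terms. Each is nonzero with probability $\lesssim r^d/|\Lambda|$, and has $H^{-1}$ norm $\lesssim1$ by the Sobolev–Poincaré inequality. Rosenthal's inequality in Hilbert space concludes the proof. ∎

### 2.3 Stability under small deformations

The Poincaré inequality bounds the effect of resampling all points in a region of size $r$ with a constant $r^2$. For deformations of size $t$, this constant improves to $rt$.

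**Lemma 2.4.** *Let $U\subset\Lambda$ be a box of diameter $\lesssim r$. Let $(Y_i,Y_i')_{i\le n}$ be i.i.d. pairs with both marginals uniform on $\Lambda$, such that $Y_i'=Y_i$ unless both points lie in $U$. Put $T\theta(y)=\mathbf E[\theta(Y_1')\,|\,Y_1=y]$, and assume that*
$$\|\theta-T\theta\|_{L^2(U)}\lesssim t\,\|\nabla\theta\|_{L^2(U)}$$
*for Lipschitz $\theta$. Then every Lipschitz $F:\Lambda^n\to\mathbb R$ satisfies*
$$\mathbf E|F(Y')-F(Y)|^2\lesssim rt\;\mathbf E\sum_i\mathbf 1_U(Y_i)|\nabla_iF(Y)|^2 .$$

*Proof.* Let $P$ be the orthogonal projection that replaces a function on $U$ by its average over $U$, and leaves it unchanged elsewhere. Then $P(1-T)=0$. Let $T_i,P_i$ act on the $i$th variable. The left-hand side equals
$$2\langle F,(1-T_1\cdots T_n)F\rangle=2\sum_i\big\langle(1-P_i)F,\;T_1\cdots T_{i-1}(1-T_i)F\big\rangle .$$
The $T_k$ are contractions. Bound $(1-P_i)F$ by the Poincaré inequality on $U$, and $(1-T_i)F$ by the assumption. ∎

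We apply this to $F=W$, conditionally on $\mu$. Almost everywhere, $\nabla_iW$ is twice the displacement of the pair containing $Y_i$.

## 3 Explicit boundary corrections

In this section $d=3$ and $\Lambda=\Sigma\times[-h,h]$.

### 3.1 The field of a wall

Let $G_0(x,z)$ be the mean-zero Neumann Green's function of $\Lambda^\pm$ if $x,z\in\Lambda^\pm$, and zero if the two points lie in different halves. Let $\bar z$ be the mirror image of $z$ in $\Sigma$. For points in the same half, $G_0(x,z)=G(x,z)+G(x,\bar z)$. Removing the wall therefore changes the field of a unit charge at $z$ by
$$K_0(x,z):=\nabla_xG(x,z)-\nabla_xG_0(x,z)=\begin{cases}\nabla_xG(x,z),&x_3z_3<0,\\-\nabla_xG(x,\bar z),&x_3z_3>0.\end{cases}$$

The distributional divergence of $K_0(\cdot,z)$ is $-\operatorname{sgn}(x_3z_3)/|\Lambda|$. Fix a smooth even function $\eta$ that vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. With the convolution taken in $x$, define
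$$K(\cdot,z)=\eta(z_3)\,\rho*\Big(K_0(\cdot,z)+\operatorname{sgn}(z_3)\frac{|x_3|-h}{|\Lambda|}\,e_3\Big).$$
The field $K(\cdot,z)$ is smooth and divergence-free. Since $K(x,\bar z)=-K(x,z)$, it has mean zero in $z$.

Put $\delta=|x-z|+|x_3|+|z_3|$. Off the wall, (2.2) gives $|\nabla^k_{x,z}K_0|\lesssim\delta^{-2-k}$. When $|x_3|\le2$ we let the $x$-derivatives fall on $\rho$. This yields
$$|\nabla_x^kK|\lesssim\frac{[x]^{-k}}{(1+\delta)^2},\qquad|\nabla_z\nabla_x^kK|\lesssim\frac{[x]^{-k}}{(1+\delta)^2}\Big(\frac1{1+\delta}+\mathbf 1_{|z_3|\le2}\Big).\tag{3.1}$$
For $|x_3|\geq2$ we also have $|K-K_0|\lesssim\delta^{-3}+\delta^{-2}\mathbf 1_{|z_3|\le2}+L^{-2}$. Integrating in $z$ gives
$$\begin{gathered}\|K_0(x,\cdot)\|_{L^2}\lesssim|x_3|^{-1/2},\qquad\|K(x,\cdot)\|_{L^2}\lesssim[x]^{-1/2},\\ \|(K-K_0)(x,\cdot)\|_{L^2}\lesssim[x]^{-1}+L^{-1/2}\quad\text{for }|x_3|\ge2.\end{gathered}\tag{3.2}$$

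The next lemma is our counterpart of [GH21, Lem. 3.1].

**Lemma 3.1.** *Let $I=\frac{|\Sigma|}{4\pi}\log L$. Then*
$$\iint|K|^2=I+O(L^2),\qquad\iint K\cdot\nabla_xG_0=-I+O(L^2).$$

*Proof.* Since $K$ is divergence-free, $\int K\cdot\nabla_xG\,dx=0$. So the second integral equals $-\iint K\cdot K_0$. By (3.2), both $\iint|K|^2$ and $\iint K\cdot K_0$ equal
$$\int_{|x_3|\ge2}\|K_0(x,\cdot)\|_{L^2}^2\,dx+O(L^2).$$

The integrand is twice the integral of $|\nabla_xG(x,z)|^2$ over the half that does not contain $x$. Replace $G$ by $\Gamma$, and this half by the corresponding half-space. By (2.2) the error is $\lesssim(|x_3|+\operatorname{dist}(x,\partial\Lambda))^{-1}$, whose integral over $\Lambda$ is $O(L^2)$. What remains is
$$\frac2{16\pi^2}\int_{|x_3|}^\infty\int_{\mathbb R^2}\frac{dz'\,ds}{(|z'|^2+s^2)^2}=\frac1{8\pi|x_3|}.$$
Integration over both halves gives $I+O(L^2)$. ∎

### 3.2 A deformation that preserves the law

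We would like to change each displacement $y-x$ by the field $K\xi$. This field depends on the points to be moved, so we let each of the two samples move the other in turn.

Let $(\mu,\nu)$ be a sample on $\Lambda$. Let $\Phi$ be the time-one flow of $-K\mu$, and put $\nu_1=\Phi_\#\nu$. Then let $\Psi$ be the time-one flow of $-K\nu_1$, and put $\mu_1=\Psi_\#\mu$. Finally, set
$$g=K(\nu_1-\mu).$$

**Lemma 3.2.** *(i) Both $(\mu,\nu_1)$ and $(\mu_1,\nu_1)$ are samples on $\Lambda$.*

*(ii) For every $k$, the fields $[x]^{k+1/2}\nabla^kK\mu$ and $[x]^{k+1/2}\nabla^kK\nu_1$ are tame. Moreover,*
$$\Phi y-y=-K\mu(y)+O_*([y]^{-2}),\qquad\Psi x-x=-K\nu_1(x)+O_*([x]^{-2}).$$

*(iii) For deterministic $\theta\in H^1(\Lambda)$, both $(\nu_1-\nu)(\theta)$ and $(\mu_1-\mu)(\theta)$ are $O_2(\|\nabla\theta\|_{L^2})$. In particular $\nabla^k(g-K\xi)(x)=O_2([x]^{-k-1})$.*

*Proof.* Given $\mu$, the map $\Phi$ is a fixed volume-preserving diffeomorphism of $\Lambda$. So $(\mu,\nu_1)$ is a sample. Conditioning next on $\nu_1$ gives the rest of (i).

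The moments of $\nabla^kK\mu(x)$ are bounded by Rosenthal's inequality and (3.1). Local suprema follow by Sobolev embedding. In particular $|K\mu(x)|\le Z(y)+\frac12|x-y|$ for all $x,y$, with $Z$ tame. Hence the trajectory of $y$ stays within distance $2Z(y)$ of $y$. Since $[x]^{-1}\le(1+|x-y|)[y]^{-1}$, Taylor's formula gives the expansion of $\Phi$. The map $\Psi$ is treated in the same way.

Given $\mu$, the variable $(\nu_1-\nu)(\theta)$ is a sum of independent centred terms. Its conditional variance is at most
$$\int|\theta\circ\Phi-\theta|^2\le\int|K\mu|^2|\nabla\theta|^2,$$
because the flow preserves volume. The same argument applies to $\mu_1-\mu$, given $\nu_1$. For the last claim, note that $g-K\xi=K(\nu_1-\nu)$. Take $\theta=\nabla_x^kK(x,\cdot)$ and use (3.1). ∎

## 4 Fluxes and potentials

We return to a sample on a general box in dimension $d\ge3$. Let $b(z)$ be $1$ plus the largest length of a pair of the extended $\pi$ with an endpoint in $B_1(z)$. Put
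$$M=\sup_z\|b(z)\|_{4d+12}.$$
For now we only know that $M\lesssim L$. We first estimate the flux in terms of $M$, and then deduce that $M\lesssim1$.

### 4.1 The flux

**Lemma 4.1.** *For every test field $f$ at scale $r$,*
$$(j-\hat\jmath)(f)=O_2(M^{d+3}r^{d-1}),\qquad(j-\nabla\varphi)(f)=O_2(M^{d+3}r^{d-2/3}).$$

*Proof.* A pair contributes $O(|x-y|^2/r)$ to $(j-\hat\jmath)(f)$. It contributes nothing unless $|x-y|\ge\operatorname{dist}(y,\operatorname{supp}f)$. Hence
$$|(j-\hat\jmath)(f)|\lesssim\frac1r\sum_{(x,y)\in\pi}\frac{(1+|x-y|)^{d+3}}{(1+\operatorname{dist}(y,\operatorname{supp}f))^{d+1}}.$$
Hölder's inequality on each unit cube gives the first claim.

The measure $j-\nabla\varphi$ annihilates smooth gradients, and $\nabla\varphi$ annihilates smooth divergence-free fields. By Lemma 2.2 and the first claim, it therefore suffices to prove that $\hat\jmath(f)=O_2(Mr^{d-2/3})$ when $f$ is divergence-free.

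Let $U\subset\Lambda$ be a box with sides $\asymp r$ that contains the support of $f$. Let $W^t$ be the optimal cost after $\nu$ has been moved for time $t$ by the flow of $f$. Keeping the old matching as a competitor gives, for $|t|\le1$,
$$W^t\le W+2t\,\hat\jmath(f)+Ct^2\sum_{(x,y)\in\pi,\;y\in U}(1+|x-y|).$$
The flow preserves volume, so Lemma 2.4 applies and gives $\|W^t-W\|_2^2\lesssim M^2r^{d+1}|t|$. Using both signs of $t$, we obtain
$$\|\hat\jmath(f)\|_2\lesssim M\big(r^{(d+1)/2}|t|^{-1/2}+r^d|t|\big).$$
Take $|t|=r^{-2/3}$. Since $d\ge3$, we have $\frac{d+1}2+\frac13\le d-\frac23$. ∎

### 4.2 The displacement

We recall the harmonic approximation theorem. Let $\pi$ be an optimal coupling, for the quadratic cost, of two finite measures $\mu,\nu$ on $\mathbb R^d$. All balls are centred at a fixed point $z$. Let $\#_R$ be the set of pairs with an endpoint in $B_R$. With $\kappa_m=m(B_R)/|B_R|$, define
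$$\mathcal E(R)=R^{-d}\!\int_{\#_R}\!|x-y|^2d\pi,\qquad\mathcal D(R)=\sum_{m\in\{\mu,\nu\}}\Big(R^{-d}\mathcal W_2^2(m|_{B_R},\kappa_m\mathbf 1_{B_R})+R^2\frac{(\kappa_m-1)^2}{\kappa_m}\Big).$$

The following is [GHO21, Thm. 1.4], together with the $L^\infty$ bound proved there.

> For every $\tau>0$ there are $\varepsilon_\tau,C_\tau>0$ with the following property. If $\mathcal E(R)+\mathcal D(R)\le\varepsilon_\tau R^2$, then all pairs of $\operatorname{supp}\pi\cap\#_{R/6}$ lie in $B_{R/3}\times B_{R/3}$, and there is a function $H$ such that
> $$\begin{gathered}R^{-d}\int_{\#_{R/6}}|y-x-\nabla H(x)|^2d\pi\le\tau\mathcal E(R)+C_\tau\mathcal D(R),\\ \sup_{B_{R/3}}\big(|\nabla H|^2+R^2|\nabla^2H|^2\big)\le C\big(\mathcal E(R)+\mathcal D(R)\big),\end{gathered}$$
> where $C$ depends only on $d$.

It applies to our extended matching, after restriction to a sufficiently large finite part.

**Proposition 4.2.** *The field $b$ is tame.*

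*Proof.* Fix $z$, and set $J(R)=\sum\rho_R(y-z)(y-x)$, the sum being over the extended $\pi$. By Lemma 4.1 and (2.3),
$$J(R)=O_2(M^{d+3}R^{-1/2}),\qquad1\le R\le L.\tag{4.1}$$

*Step 1: one scale.* Let $\theta<1/6$. Assume that $\mathcal E(R)+\mathcal D(R)\le c_\theta R^2$, with $c_\theta$ small. Assume also that
$$(\mu+\nu)(B_s)\le4|B_s|,\qquad\rho_s*\nu(z)\ge\tfrac12\tag{4.2}$$
for $s=\theta R$. Apply the theorem with $\tau=\theta^{d+2}$, and put $a=\nabla H(z)$. On $\#_{\theta R}$ we have $|x-z|\le\theta R+|x-y|$. The bound on $\nabla^2H$ therefore gives
$$(\theta R)^{-d}\int_{\#_{\theta R}}|y-x-a|^2d\pi\le C\theta^2\mathcal E(R)+C_\theta\mathcal D(R).$$

There are two bounds on $|a|^2$. By the theorem it is at most $C(\mathcal E(R)+\mathcal D(R))$. By (4.2) it is also at most $C|J(\theta R)|^2$ plus a constant times the last display. Hence
$$\mathcal E(\theta R)\le C_0\theta^2\mathcal E(R)+C_\theta\mathcal D(R)+C_0\min\{\mathcal E(R),|J(\theta R)|^2\},\tag{4.3}$$
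with $C_0$ independent of $\theta$.

*Step 2: iteration.* Fix $\varepsilon\in(0,1/4)$. Choose $\theta$ with $C_0\theta^2\le\theta^\varepsilon/2$ and $4C_0\le\theta^{-\varepsilon}$. Constants may now depend on $\varepsilon$. Let $r$ be large, with $r^{2\varepsilon}\le L$, and consider the scales $R_k=\theta^kL\ge r^{2\varepsilon}$. Suppose that:

- $\mathcal E(L)\le(L\vee r)^\varepsilon$;
- at all these scales, (4.2) holds and $\mathcal D(R_k)\le(R_k\vee r)^\varepsilon$;
- $|J(R_k)|\le1$ whenever $R_k\ge r$.

Lemma 2.3 with $U=\Lambda$ gives $\mathcal E(L)\lesssim W/|\Lambda|=O_*(1)$. By Lemma 2.3 and Rosenthal's inequality, the first two conditions fail with probability $\lesssim1/r$. By (4.1), the third fails with probability $\lesssim M^{2d+6}/r$.

While $R_{k+1}\ge r$, we use the second term of the minimum in (4.3). It gives $\mathcal E(R_{k+1})\le\frac12\theta^\varepsilon\mathcal E(R_k)+CR_k^\varepsilon$, and so $\mathcal E(R_k)\lesssim R_k^\varepsilon$.

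At smaller scales we use the first term. It gives $\mathcal E(R_{k+1})\le\frac12\theta^{-\varepsilon}\mathcal E(R_k)+Cr^\varepsilon$, and so $\mathcal E(R_k)\lesssim r^\varepsilon(r/R_k)^\varepsilon\le r^{2\varepsilon}$.

For large $r$, these bounds imply the smallness assumption of Step 1 at every stage. At the last scale $R_k\asymp r^{2\varepsilon}$, we get $b(z)^2\lesssim 1+R_k^d\,\mathcal E(R_k)\lesssim r^{2(d+1)\varepsilon}$. Thus
$$\mathbf P\big(b(z)>Cr^{(d+1)\varepsilon}\big)\lesssim M^{2d+6}/r.$$
This also holds if $r^{2\varepsilon}>L$, because $b\lesssim L$.

*Step 3: conclusion.* Since $\varepsilon$ is arbitrary, $\mathbf P(b(z)>\lambda)\lesssim_NM^{2d+6}\lambda^{-N}$ for every $N$. So $\|b(z)\|_p\lesssim_{p,N}M^{(2d+6)/N}$ for $p<N$. Taking $p=4d+12$ and $N$ large gives $M\lesssim M^{1/2}$. Hence $M\lesssim1$, and all moments of $b(z)$ are bounded. ∎

Combining this with Lemma 4.1 and (2.3), we obtain for test fields at scale $r$
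$$(j-\nabla\varphi)(f)=O_2(r^{d-2/3}),\qquad j(f),\ \hat\jmath(f)=\begin{cases}O_2(r^{d-1/2}),&d=3,\\O_2(r^{d-2/3}),&d\ge4.\end{cases}\tag{4.4}$$

### 4.3 The potentials

**Proposition 4.3.** *The fields $\nabla u$, $\nabla v$ and $u+v$ are tame. Furthermore, for $y,y'\in\Lambda$,*
$$v(y)-v(y')=O_2\big(1+|y-y'|^{1/2}\big).$$

*Proof.* Given $y$, let $(x,y)$ realise equality in (2.1). For almost every $y$, $\nabla v(y)=2(y-x)$. For any $(x',y')\in\pi$, (2.1) gives $(x-x')\cdot(y-y')\ge0$. If the angle between $y-y'$ and $y-x$ is at most $\pi/3$, it follows that
$$\tfrac12|y-x|\le|y'-x'|+|y-y'|.$$
Every cone of this aperture with apex $y$ contains a point $y'$ of the extended $\nu$ within a tame distance, uniformly in its direction. So $|y-x|$ is tame, and hence so is $\nabla v$. By symmetry $\nabla u$ is tame. The identity $u(x)+v(y)=|x-y|^2$ then shows that $u+v$ is tame.

For the last claim it suffices to show that test fields at scale $r$ satisfy
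$$\int f\cdot\nabla v=O_2(r^{d-1/2}).\tag{4.5}$$
Indeed, $v-\rho*v$ is tame. The function $\rho_r-\rho_{2r}$ is the divergence of $r^{1-d}$ times a bump at scale $r$. So is $\rho_r(\cdot-y)-\rho_r(\cdot-y')$ when $r\ge|y-y'|$. One then sums (4.5) over dyadic $r\lesssim1+|y-y'|$.

To prove (4.5), we change the density of $\nu$ in two ways, by resampling and by transport. Let $U\subset\Lambda$ be a box with sides $\asymp r$ that contains the support of $f$. Put $t=\pm cr^{-1/2}$, with $c$ small. Then $S=\mathrm{id}+tf$ is a diffeomorphism of $U$. It pushes Lebesgue measure forward to a density $\varrho$ with
$$\varrho-1=-t\operatorname{div}f+O(t^2r^{-2}),\qquad|\varrho-1|\le p:=C|t|/r\le1 .$$

Independently for each $Y_i\in U$, and with probability $p$, replace $Y_i$ by a fresh point with density $(\varrho-1+p)/(p|U|)$ on $U$. Call the resulting points $Z_i$. Their density is proportional to $\varrho$, so the points $Y_i'=S^{-1}(Z_i)$ are uniform. We mark objects attached to $(X,Y')$ with a prime.

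The operator $T$ of Lemma 2.4 is $(1-p)\theta\circ S^{-1}$ plus $p$ times an average of $\theta$ against a density $\lesssim|U|^{-1}$. Hence $\|\theta-T\theta\|_{L^2(U)}\lesssim(|t|+pr)\|\nabla\theta\|_{L^2(U)}$, and
$$W'-W=O_2\big((r^{d+1}|t|)^{1/2}\big)=O_2(r^{d-1}).$$

The optimal cost for $(X,Z)$ is bounded from below by (2.1), and from above by means of $\pi'$. Together with (4.4), this gives
$$\sum_i\big(v(Z_i)-v(Y_i)\big)\le W'-W+2t\,\hat\jmath\,'(f)+Ct^2\nu(U)=O_2(r^{d-1}).\tag{4.6}$$

With $\kappa=\nu(U)/|U|$, the conditional expectation of the left-hand side given $(X,Y)$ is
$$\kappa\int_U(\varrho-1)v+p\int_Uv\,d(\kappa\,dx-\nu).$$
Both terms are unchanged when a constant is added to $v$. As $\nabla v$ is tame and $\kappa-1=O_*(r^{-d/2})$, the first term is $t\int f\cdot\nabla v+O_*(r^{d-1})$. For the second, tameness gives $\sup_U|\nabla v|=O_*(r^{1/2})$, and Lemma 2.3 gives $\mathcal W_1(\nu|_U,\kappa\mathbf 1_U)=O_*(r^d)$. So the second term is $O_*(pr^{d+1/2})=O_*(r^{d-1})$.

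Therefore (4.6) shows that the positive part of $t\int f\cdot\nabla v$ is $O_2(r^{d-1})$. The two signs of $t$ give (4.5). ∎

## 5 Proofs of the main results

Let $\Lambda=\Sigma\times[-h,h]$, with halves of integer volume $m$. Theorems 1.1 and 1.2 follow from the next statement.

**Proposition 5.1.** *For $d=3$ one has*
$$2w(\Lambda^+)-w(\Lambda)=\frac{|\Sigma|}{2\pi}\log L+O(L^2).$$
*For $d\ge4$ and large $L$ one has $2w(\Lambda^+)-w(\Lambda)\asymp L^{d-1}$.*

### 5.1 Comparing the two problems

Take four independent sequences $X_i^\pm,Y_i^\pm$ of independent uniform points in $\Lambda^\pm$. Their first $m$ terms form the *split sample* $(\mu_0,\nu_0)$, which consists of independent samples on the two halves. We solve the matching problem in each half, and denote the combined objects by $W_0,\pi_0,j_0,u_0,v_0$. We also put $\xi_0=\nu_0-\mu_0$ and $\varphi_0=G_0\xi_0$. Thus $\mathbf EW_0=2w(\Lambda^+)$.

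Let $N,N'$ be independent $\mathrm{Bin}(2m,\frac12)$ variables. Form $\mu$ from the first $N$ points $X_i^+$ and the first $2m-N$ points $X_i^-$. Form $\nu$ in the same way using $N'$. Then $(\mu,\nu)$ is a sample on $\Lambda$. The points that belong to only one of the two configurations are called *surplus points*.

For $d=3$, let $\Phi,\Psi,\mu_1,\nu_1$ be as in Section 3.2. For $d\ge4$, take $\Phi=\Psi=\mathrm{id}$ and $(\mu_1,\nu_1)=(\mu,\nu)$. Objects attached to the sample $(\mu_1,\nu_1)$ carry the index $1$, so $\mathbf EW_1=w(\Lambda)$.

Fix $z_0\in\Sigma$. We normalise $v_1$ and the two parts $v_0^\pm$ of $v_0$ to vanish at $z_0$.

**Lemma 5.2.** *Let $F$ be one of $u_0$, $v_0$, $u_1\circ\Psi$, $v_1\circ\Phi$. The expected sum of $|F|$ over the surplus points is $\lesssim L^{(d+1)/2}$.*

*Proof.* By Proposition 4.3 and Lemma 3.2, $\sup_{B_1(z)}|F|=O_2(L^{1/2})$. The function $F$ is determined by one of the two configurations; let $\lambda$ be the counting measure of all its points.

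Condition on $N$, $N'$ and that unlabelled configuration. Each surplus point is then either uniform in a half, or uniformly chosen among at least $m$ atoms of $\lambda$. So the conditional expectation of the sum is at most a constant times
$$\frac{|N-m|+|N'-m|}m\int|F|\,d(dx+\lambda).$$
The first factor is $O_3(m^{-1/2})$ and the second is $O_{3/2}(mL^{1/2})$. ∎

We have $W_1=\mu(u_1\circ\Psi)+\nu(v_1\circ\Phi)$. Lemma 5.2 and (2.1) therefore show that every matching $\pi'$ of the split sample, whether or not it crosses the wall, satisfies
$$\mathbf EW_1\le\mathbf E\sum_{(x,y)\in\pi'}|\Phi y-\Psi x|^2+O(L^{(d+1)/2}).\tag{5.1}$$

For the opposite direction, let $\tilde\pi=\{(x,y):(\Psi x,\Phi y)\in\pi_1\}$. This is a matching of $(\mu,\nu)$ with tame lengths. Let $\tilde\jmath$ be its flux, defined in the same way as $j$. Let $\omega$ be the signed measure on $\Sigma$ with mass $+1$ where a segment $[x,y]$ of $\tilde\pi$ enters $\Lambda^+$, and mass $-1$ where one leaves it. For smooth $\chi$,
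$$\omega(\chi)=\xi(\mathbf 1_{\Lambda^+}\chi)-\tilde\jmath(\mathbf 1_{\Lambda^+}\nabla\chi).\tag{5.2}$$

**Lemma 5.3.** *Suppose that every test function $\chi$ at scale $r$ whose support meets $\Sigma$ satisfies*
$$\omega(\chi)=O_2\big(r^{d-1}(r^{-2/3}+L^{-1/2})\big).\tag{5.3}$$
*Then $\mathbf EW_0\le\mathbf E\sum_{(x,y)\in\tilde\pi}|y-x|^2+O(L^{d-1})$.*

*Proof.* By Lemma 5.2,
$$\mathbf EW_0=\mathbf E\sum_{(x,y)\in\tilde\pi}\big(u_0(x)+v_0(y)\big)+O(L^{d-1}).$$
If $x$ and $y$ lie in the same half, the summand is at most $|y-x|^2$. Put $V=v_0^+-v_0^-$ on $\Sigma$. If $[x,y]$ enters $\Lambda^\pm$ at a point $z$, then by Proposition 4.3 the summand is $\pm V(z)+O_*(1)$. So it remains to show that $\mathbf E|\omega(V)|\lesssim L^{d-1}$.

For each dyadic $r\lesssim L$, choose a partition of unity $(\chi_{r,a})_a$ on $\Sigma$ by test functions at scale $r$, with bounded overlap. Choose points $z_{r,a}\in\Sigma\cap\operatorname{supp}\chi_{r,a}$. At the largest scale, use the single function $1$ and the point $z_0$. Set $V_r=\sum_a\chi_{r,a}V(z_{r,a})$.

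The field $V-V_1$ is tame, so $\omega(V-V_1)=O_*(L^{d-1})$. At the largest scale $V_r=0$. In between, on $\Sigma$,
$$V_r-V_{2r}=\sum_{a,a'}\chi_{r,a}\chi_{2r,a'}\big(V(z_{r,a})-V(z_{2r,a'})\big).$$
There are $O((L/r)^{d-1})$ nonzero terms. Their coefficients are $O_2(r^{1/2})$ by Proposition 4.3. By Cauchy–Schwarz and (5.3),
$$\sum_r\mathbf E|\omega(V_r-V_{2r})|\lesssim L^{d-1}\sum_r\big(r^{-1/6}+(r/L)^{1/2}\big)\lesssim L^{d-1}.\qquad∎$$

### 5.2 Dimension three

*Proof of Proposition 5.1 for $d=3$.*

*Step 1: the deformation cancels the flux through the wall.* We verify (5.3). Let $f=\mathbf 1_{\Lambda^+}\nabla\chi$. Then $|f|\lesssim r^{-1}$, and $|\nabla f|\lesssim r^{-2}$ off the wall.

The contribution of $(x,y)\in\tilde\pi$ to $j_1(f)-\tilde\jmath(f)$ is
$$f(y)\cdot(\Phi y-y)-f(x)\cdot(\Psi x-x)$$
up to an error. The error is $O_*(r^{-2})$ if $x,y,\Psi x,\Phi y$ lie in the same half, and $O_*(r^{-1})$ otherwise. Only pairs within a tame distance of the support of $\chi$ contribute, so the errors add up to $O_*(r)$. Lemma 3.2(ii) then gives
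$$j_1(f)-\tilde\jmath(f)=\mu(f\cdot K\nu_1)-\nu(f\cdot K\mu)+O_*(r).$$

Now $\nu$ is independent of $\mu$, and $\mu$ is independent of $\nu_1$. We may therefore replace both sums by Lebesgue integrals, at a cost $O_2(\|f\|_{L^2})=O_2(r^{1/2})$. So
$$\tilde\jmath(f)=j_1(f)-\int f\cdot g+O_2(r).\tag{5.4}$$

We express each term of (5.2) and (5.4) through $\xi$.

- By (4.4) and Lemma 2.1(ii), $j_1(f)=\int f\cdot\nabla\varphi_1+O_2(r^{4/3})$. The integral equals $\xi_1(\theta)$, where $\theta=\int f(x)\cdot\nabla_xG(x,\cdot)\,dx$. The field $\nabla\theta$ is the orthogonal projection of $f$ onto gradients. By Lemma 3.2(iii), replacing $\xi_1$ by $\xi$ costs $O_2(r^{1/2})$.
- By Lemma 3.2(iii), $\int f\cdot g=\int f\cdot K\xi+O_2(r\log2r)$.
- By the definition of $G_0$,
$$\xi(\mathbf 1_{\Lambda^+}\chi)=\int f\cdot\nabla G_0\xi+\frac{\xi(\Lambda^+)}m\int_{\Lambda^+}\chi.$$
The last term is $O_2(r^3L^{-3/2})$.

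Altogether,
$$\omega(\chi)=\int f\cdot(K-K_0)\xi+O_2\big(r^{4/3}+r^2L^{-1/2}\big).$$
By (3.2) and Minkowski's inequality, the integral is $O_2(r\log2r+r^2L^{-1/2})$. This proves (5.3).

*Step 2: the cost of the deformation.* For a pair $(x,y)$ of tame length, Lemma 3.2(ii) gives
$$(\Phi y-\Psi x)-(y-x)=g(y)+O_*([y]^{-3/2}).$$
Within a tame distance of $y$, the field $g$ varies by $O_*([y]^{-3/2})$. Since $\int_\Lambda[y]^{-3/2}dy\lesssim L^2$, expanding the squares yields
$$\begin{aligned}\sum_{\pi_0}|\Phi y-\Psi x|^2&=W_0+2j_0(g)+\nu_0(|g|^2)+O_*(L^2),\\ \sum_{\tilde\pi}|y-x|^2&=W_1-2j_1(g)+\nu(|g|^2)+O_*(L^2).\end{aligned}\tag{5.5}$$

Apply Lemma 2.1(i) to $\nu_0-dx$ and to $\nu-dx$, with $\alpha=3/2$ and $\gamma=1$. Up to $O(L^2)$, both quadratic terms in (5.5) then have expectation $\mathbf E\int|g|^2=2\iint|K|^2$. By Lemma 3.1 this is $2I+O(L^2)$.

Since $g$ is divergence-free, $j_1(g)=(j_1-\nabla\varphi_1)(g)$. Lemma 2.1(i) with $\alpha=2/3$ and $\gamma=1/2$ gives $\mathbf E|j_1(g)|\lesssim L^2$.

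To treat $j_0(g)$, put $g_0=K\xi_0$. Given $N$ and $N'$, the field $K(\xi-\xi_0)$ is a sum of independent terms, one for each surplus point. There are $O_*(L^{3/2})$ such points. By (3.1), the $k$th derivative of each term has mean $O([x]^{-k}L^{-2})$ and variance $O([x]^{-2k}L^{-3})$. With Lemma 3.2(iii), we get
$$\nabla^k(g-K\xi)=O_2([x]^{-k-1}),\qquad\nabla^k(K\xi-g_0)=O_2([x]^{-k}L^{-1/2}).$$

Lemma 2.1(i) for $j_0$, with $\alpha=1/2$, now gives $\mathbf E|j_0(g-g_0)|\lesssim L^2$. The same lemma for $j_0-\nabla\varphi_0$, with $\alpha=2/3$ and $\gamma=1/2$, gives $\mathbf E|(j_0-\nabla\varphi_0)(g_0)|\lesssim L^2$.

Finally, the points of the split sample are independent, and $\nabla_xG_0(x,\cdot)$ has mean zero on each half. So only the diagonal terms contribute to the expectation of $\int g_0\cdot\nabla\varphi_0$. By Lemma 3.1,
$$\mathbf Ej_0(g)=2\iint K\cdot\nabla_xG_0+O(L^2)=-2I+O(L^2).$$

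*Step 3: conclusion.* Insert these values in (5.5). Inequality (5.1) with $\pi'=\pi_0$ gives $\mathbf EW_1\le\mathbf EW_0-2I+O(L^2)$. Lemma 5.3 gives $\mathbf EW_0\le\mathbf EW_1+2I+O(L^2)$. ∎

### 5.3 Higher dimensions

*Proof of Proposition 5.1 for $d\ge4$.* Here $\tilde\pi=\pi_1$. The first term of (5.2) is $O_2(r^{d/2})$, and $d/2\le d-2$. The second is $O_2(r^{d-5/3})$ by (4.4) and Lemma 2.1(ii). So (5.3) holds, and Lemma 5.3 gives the upper bound.

For the lower bound we improve $\pi_0$ by exchanges across the wall. Take $p,q\in\Sigma$ with $|p-q|=1$, both at distance at least $1$ from $\partial\Lambda$. Put $P^\pm=B_{1/10}(p)\cap\Lambda^\pm$ and $Q^\pm=B_{1/10}(q)\cap\Lambda^\pm$. We claim that, for some $c>0$ independent of $p,q,L$,
$$\mathbf P(\pi_0\text{ contains a pair in }P^+\times Q^+)\ge c.\tag{5.6}$$

Let $k$ be an integer, to be fixed independently of $L$. First consider $m-k$ points of each kind in $\Lambda^+$, which we call old, and let $u,v$ be their potentials. After a dilation close to the identity, Propos 4.3 applies to them. Put $\mathcal G(x,y)=|x-y|^2-u(x)-v(y)\ge0$.

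There are $c_0,A>0$, independent of $k$ for $m\geq2k$, such that the following hold together with probability at least $c_0$:

- no old point lies in $P^+\cup Q^+$;
- for every $s\ge1$, the ball $B_s(p)$ contains at most $As^d$ old points;
- $\mathcal G\le A$ on $P^+\times Q^+$, and $\mathcal G(x,y)\ge\frac14|y-p|^2-A$ on $P^+\times\Lambda^+$.

Indeed, the probability of the first event is bounded below. The probabilities of the others tend to $1$ as $A\to\infty$. For the third, we use that $\nabla u$ and $u+v$ are tame, and that $|\nabla v(y)|\le Z+\frac14|y-p|$ for all $y$, with $Z=O_*(1)$.

On this event, add $k$ points $X$ in $P^+$ and $k$ points $Y$ in $Q^+$. The optimal matching of the enlarged configuration minimises $\sum\mathcal G$. Keeping the old matching and pairing the new points with each other gives $\sum\mathcal G\le kA$.

Suppose that no two new points are matched. Then the new points $X$ have $k$ distinct old partners. At least half of these lie at distance at least $(k/2A)^{1/d}$ from $p$. For $k$ large this forces $\sum\mathcal G>kA$, a contradiction. We fix such a $k$.

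There are $\binom mk^2$ choices for the indices of the new points. The corresponding events are disjoint, because the old points avoid $P^+\cup Q^+$. Each has probability at least $c_0(|P^+||Q^+|/m^2)^k$. This proves (5.6).

By symmetry and the independence of the halves, with probability at least $c^2$ the matching $\pi_0$ contains pairs $(x,y)\in P^+\times Q^+$ and $(x',y')\in Q^-\times P^-$. Replacing them by $(x,y')$ and $(x',y)$ lowers the cost by at least $2(0.8)^2-2(0.2)^2>1$.

The wall has room for $\gtrsim L^{d-1}$ disjoint such sites. Let $\pi'$ be obtained by making one exchange at every site where it is possible. Then (5.1) gives
$$\mathbf EW_1\le\mathbf EW_0-c'L^{d-1}+O(L^{(d+1)/2}).$$
The last term is negligible for $d\ge4$. ∎

### 5.4 Summation over scales

*Proof of Theorems 1.1 and 1.2.* Let $\ell=n^{1/d}$ and $e(\ell)=\ell^{-d}w(\ell\Omega)$. By scaling, $\mathbf EC_n(\Omega)=\ell^{d-2}e(\ell)$.

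We first check that $e(\ell)\to\beta_d$. For the cube this is (1.1). Suppose that a box is tiled by a fixed number of congruent boxes. The proof of (5.1), with multinomial counts and $\Phi=\Psi=\mathrm{id}$, shows that its expected cost per unit volume is at most that of a tile, plus $o(1)$. Rounding the number of points per tile adds only $O(1)$ surplus points. A box with commensurable sides both tiles a cube and is tiled by cubes, so the claim holds for it. Any other box is the image of such a box under a linear map close to the identity, which changes all costs by a factor close to $1$.

Now pass from $\ell\Omega$ to $2\ell\Omega$ by doubling one side at a time, and apply Proposition 5.1 at each step. For $d=3$, the walls that divide $2\ell\Omega$ into eight copies of $\ell\Omega$ have total area $2\ell^2|\partial\Omega|$. Hence
$$8w(\ell\Omega)-w(2\ell\Omega)=\frac{|\partial\Omega|}\pi\,\ell^2\log\ell+O(\ell^2),$$
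that is,
$$e(\ell)-e(2\ell)=\frac{|\partial\Omega|}{8\pi}\,\frac{\log\ell}\ell+O(\ell^{-1}).$$
Summing over $\ell,2\ell,4\ell,\dots$ gives
$$e(\ell)=\beta_3+\frac{|\partial\Omega|}{4\pi}\,\frac{\log\ell}\ell+O(\ell^{-1}),$$
which is Theorem 1.1. For $d\ge4$ the same steps give $e(\ell)-e(2\ell)\asymp\ell^{-1}$. So $e(\ell)-\beta_d\asymp\ell^{-1}$, which is Theorem 1.2. ∎

*Proof of Theorem 1.3.* Proposition 4.2 for $\Lambda=n^{1/d}\Omega$ gives $\mathbf E\sum_{(x,y)\in\pi}|x-y|^q\lesssim_qn$. Rescaling to $\Omega$ gives the claim. ∎
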